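\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Tm}{\mathbb{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\sinc}{\operatorname{sinc}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\def\proof{\noindent\textsc{Proof. }}
\def\qed{\mbox{}\hfill$\square$\medskip}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{Negative Schwarzian derivative and Mather theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Abstract:
We determine all the minimizing orbits and all the Mather measures of the standard map for $k\geq 4/3$, the whole range of Mather's theorem on the absence of invariant circles. The minimizing orbits form a uniformly hyperbolic set, conjugate to the shift on balanced sequences. Each cohomology class has a single Mather measure, which is periodic outside a set of classes of dimension zero. The proof extends to minimizers of twist maps the theory of interval maps with negative Schwarzian derivative. It also applies to coupled standard maps in any dimension.

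\medskip

R\'esum\'e:
Nous d\'eterminons toutes les orbites minimisantes et toutes les mesures de Mather de l'application standard pour $k\geq 4/3$. Ces orbites forment un ensemble uniform\'ement hyperbolique, conjugu\'e au d\'ecalage sur les suites \'equilibr\'ees. Chaque classe de cohomologie admet une seule mesure de Mather, p\'eriodique hors d'un ensemble de classes de dimension nulle. La preuve repose sur la d\'eriv\'ee schwarzienne et s'applique aussi aux applications standard coupl\'ees, en toute dimension.

\newpage

Bernard and Buffoni showed in \cite{BB} that Mather measures are the cheapest transports of a measure onto itself, and they recovered in this way the fact that these measures live on Lipschitz graphs. The general theory does not say what the measures are. The question is already open for the basic example, the standard map
$$
(x,v)\longmapsto (x+v+k\sin x,\ v+k\sin x),
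$$
whose minimizing orbits are the ground states of the Frenkel--Kontorova chain.

The expected answer goes back to Greene \cite{Gr} and Aubry \cite{Au83}. The last rotational invariant circle should break at $k\approx 0.9716$. Beyond this value the minimizers should be hyperbolic, and the rotation number should be rational for almost every cohomology class. In Aubry's words, the devil's staircase should be complete.

The absence of circles was proved by Mather \cite{Ma84} for $k>4/3$, and then, with a computer, by MacKay and Percival \cite{MP} for $k\geq 63/64$. The rest of the picture was obtained for large $k$, when the minimizers stay near the bottom of the wells of the potential, see \cite{AA,Au92,VT}, and \cite{MM} in higher dimension. The best explicit result on hyperbolicity that we know is Goroff's \cite{Go}, see also \cite{Ar}, which requires $k>2\sqrt{1+\pi^2}\approx 6.59$. Shi and Xue \cite{SX} have recently proved that the staircase of a twist map is complete \emph{provided} the minimizers are uniformly hyperbolic. Theorems on generic hyperbolicity, such as \cite{CFR,DST}, give no information on a prescribed map.

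We establish the whole picture for $k\geq 4/3$. In this range minimizers can spend most of their time where the potential is concave, so convexity of the wells cannot be the reason for hyperbolicity. We use the fourth variation of the action instead. The relevant quantity is a Schwarzian derivative, and our general result is an analogue of Singer's theorem \cite{Si} on the attracting orbits of interval maps. We have not seen this tool used for minimizers of twist maps before.

The result is partial in two respects. The parameters between Greene's value and $4/3$ remain open, and our criterion concerns a class of costs, not all the Lagrangians of \cite{BB}.

\section{Introduction}

This section contains the definitions and the statements. The classical facts that we use are listed in the appendix.

\subsection{Cost, map and minimizers}

Let $B$ be a symmetric positive definite $n\times n$ matrix with $B\leq Id$. Let $V(x)=\sum_i V_i(x^i)$, where the functions $V_i$ are $C^4$ and $2\pi$-periodic. We consider on $\Rm^n\times\Rm^n$ the cost
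$$
h(x,y)=\tfrac12\langle B(y-x),y-x\rangle+V(x).
$$
A configuration $x=(x_j)_{j\in\Zm}$ of points of $\Rm^n$ is called \emph{minimizing} if
$$
\mA(x,\eta):=\sum_j \big(h(x_j+\eta_j,x_{j+1}+\eta_{j+1})-h(x_j,x_{j+1})\big)\geq 0
$$
for each finitely supported $\eta$. It is then \emph{stationary}, that is
\begin{equation}\label{EL}
B(x_{j+1}-2x_j+x_{j-1})=\nabla V(x_j).
\end{equation}
It is also \emph{stable}, which means that it is stationary and that the form
$$
Q_x(\eta)=\sum_j\big(\langle B(\eta_{j+1}-\eta_j),\eta_{j+1}-\eta_j\rangle+d^2V(x_j)(\eta_j,\eta_j)\big)
$$
is non-negative on $\ell^2$. Equation (\ref{EL}) says that $(x_j,x_j-x_{j-1})$ projects to an orbit of the twist map
$$
f(x,v)=\big(x+v+B^{-1}\nabla V(x),\ v+B^{-1}\nabla V(x)\big)
$$
of $\Tm^n\times\Rm^n$, where $\Tm=\Rm/2\pi\Zm$. We denote by $\Lambda$ the union of the orbits given by minimizing configurations. This set is closed, invariant, and $2\pi\Zm^n$-periodic in $v$.

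\subsection{Mather theory}

Assume here that $n=1$. A compactly supported invariant probability measure $m$ has an action $\int h(x-v,x)\,dm$ and a rotation number $\frac1{2\pi}\int v\,dm$. Let $\beta(\omega)$ be the least action among measures of rotation number $\omega$. The \emph{Mather measures of class} $c\in\Rm$ are those which minimize $\int (h(x-v,x)-cv)\,dm$. They have a common rotation number $\omega(c)$, characterized by $2\pi c\in\partial\beta(\omega(c))$. The graph of $c\mapsto\omega(c)$ is the devil's staircase. We denote by $\Lambda_\omega$ the union of the minimizing orbits of rotation number $\omega$.

For smooth $V$, the map $f$ is the time-one map of a Lagrangian \cite{Mo}. Theorem C of \cite{BB} then identifies the Mather measures of class $c$ with the minimizers of $\mu\mapsto C(\mu,\mu)$, where $C$ is the optimal transport cost induced on the circle by $h(x,y)-c(y-x)$. The next theorem solves this problem for the standard map.

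\subsection{The standard map}

The standard map is the case $n=1$, $B=1$, $V=-k\cos$. If a configuration avoids $\pi+2\pi\Zm$, its \emph{itinerary} is the sequence of integers $a_j$ such that $|x_j-2\pi a_j|<\pi$, and its \emph{code} is the sequence $b_j=a_j-a_{j-1}$. A sequence of integers is \emph{balanced} if any two sums of the same number of consecutive terms differ by at most one. Let $\mB\subset\Zm^\Zm$ be the set of balanced sequences.

\medskip
\noindent\textbf{Theorem A.}
\begin{itshape}
The following holds for the standard map with $k\geq 4/3$.

\noindent\textbf{Hyperbolicity:}
The set $\Lambda$ is uniformly hyperbolic and has Hausdorff dimension zero.

\noindent\textbf{Coding:}
Each minimizing configuration has a code. The code is a homeomorphism from $\Lambda$ onto $\mB$, which conjugates $f$ to the shift.

\noindent\textbf{Uniqueness:}
Each class $c$ has exactly one Mather measure. For rational $\omega$, the set $\Lambda_\omega$ contains exactly one periodic orbit. For irrational $\omega$, it is a minimal Cantor set whose gaps form a single orbit.

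\noindent\textbf{Staircase:}
The function $\omega(c)$ takes each rational value on a non-trivial interval. The set of classes where it is irrational has Hausdorff dimension zero.

\noindent\textbf{Dependence on $k$:}
The minimizing configuration with a given itinerary, and each number $\beta(\omega)$, are real analytic functions of $k\in\,]4/3,\infty[$.
\end{itshape}
\medskip

Here is an example. By uniqueness, the periodic minimizer of rotation number $1/3$ is symmetric. It consists of the points $-p,0,p$, where $3p+k\sin p=2\pi$. For $4/3\leq k<\pi/2$ we have $p>\pi/2$, so $V''$ is negative at two of the three points of this hyperbolic orbit.

The uniqueness statements do not follow from hyperbolicity alone, since potentials with several harmonics can have hyperbolic cantori with several orbits of gaps \cite{BM}. Theorem A is proved in section \ref{description}.

\subsection{Negative Schwarzian derivative}

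We return to arbitrary $n$, $B$ and $V_i$. We set $g_i(x)=2x+V_i'(x)$, and we recall that the Schwarzian derivative is
$$
Sg=\frac{g'''}{g'}-\frac32\Big(\frac{g''}{g'}\Big)^2 .
$$

\begin{defn}
A Schwarzian box is a product $I=I_1\times\dots\times I_n$ of compact intervals of length less than $2\pi$, such that $g_i'>0$ and $Sg_i<0$ on $I_i$. A configuration stays in $I$ if $x_j\in I+2\pi a_j$ for some sequence $a_j\in\Zm^n$, called its itinerary.
\end{defn}

\noindent\textbf{Theorem B.}
\begin{itshape}
Let $I$ be a Schwarzian box. There exist $\lambda>0$, $C>0$ and $\theta\in\,]0,1[$ with the following properties.

\noindent\textbf{Hyperbolicity:}
If $x$ is minimizing and stays in $I$, then $Q_x(\eta)\geq\lambda\|\eta\|^2$ for all $\eta\in\ell^2$. The corresponding orbits form a uniformly hyperbolic set.

\noindent\textbf{Coding:}
If $x$ and $y$ are minimizing and stay in $I$, and if their itineraries agree for $|j|\leq N$, then $|x_0-y_0|\leq C\theta^N$.
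\end{itshape}
\medskip

Uniqueness extends to the metastable states of the chain:

\medskip
\noindent\textbf{Addendum.}
\begin{itshape}
Two stable configurations which stay in $I$ and have the same itinerary are equal.
\end{itshape}
\medskip

No convexity of $V$ on $I$ is assumed. These results are proved in sections \ref{fourth} and \ref{comparison}.

\subsection{Case of coupled standard maps}

\noindent\textbf{Theorem C.}
\begin{itshape}
Let $V_i=-k_i\cos$, with $k_i\geq 2$ for each $i$. For every dimension $n$ and every matrix $0<B\leq Id$, all the stable configurations stay in one Schwarzian box. Consequently, the set $\Lambda$ of all minimizing orbits is uniformly hyperbolic, and each stable configuration is determined by the sequence of wells that it visits.
\end{itshape}
\medskip

The threshold depends neither on the dimension nor on the signs of the couplings. The proof is in section \ref{location}.

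\section{The fourth variation}\label{fourth}

We prove the first half of Theorem B. We use a single index $\alpha=(j,i)$ for the coordinates of a configuration, and we write $g_\alpha=g_i$. Let $T$ be the symmetric operator
$$
(T\eta)_j=2(Id-B)\eta_j+B(\eta_{j+1}+\eta_{j-1}).
$$
Equation (\ref{EL}) becomes $(Tx)_\alpha=g_\alpha(x_\alpha)$. The form $Q_x$ is that of the operator $D-T$, where $D$ is diagonal with entries $g_\alpha'(x_\alpha)$.

\begin{lem}\label{flip}
If $D-T\geq\lambda\geq 0$, then $D+T\geq\lambda$. In particular $Q_x(\eta)\leq 2\langle D\eta,\eta\rangle$ for each stable $x$.
\end{lem}

\proof
Let $U$ be the isometry $(U\eta)_j=(-1)^j\eta_j$. We have
$$
D+T=U(D-T)U+4(Id-B)\geq\lambda .
$$
It follows that $D-T\leq 2D$.
\qed

\begin{lem}\label{sup}
There exists $\kappa>0$ such that $Q_x(\eta)\geq \kappa\|\eta\|_\infty^2$ for each minimizing $x$ which stays in $I$ and each finitely supported $\eta$.
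\end{lem}

\proof
In this proof, sums run over $\alpha$, and the derivatives of $g=g_\alpha$ are taken at $x_\alpha$. Since $x$ is stationary and the kinetic energy is quadratic, we have
$$
\mA(x,\eta)=\frac12Q_x(\eta)+\frac16\sum g''\eta^3+\frac1{24}\sum g'''\eta^4+o(1)\sum\eta^4 .
$$
Here $o(1)$ tends to zero with $\|\eta\|_\infty$, uniformly in $x$ and in the support of $\eta$. We introduce the correction $\zeta=-g''\eta^2/(4g')$, and we average the expansions at $\eta+\zeta$ and at $-\eta+\zeta$. Minimality gives
$$
0\leq\frac12Q_x(\eta)+\frac12Q_x(\zeta)+\frac12\sum g''\eta^2\zeta+\frac1{24}\sum g'''\eta^4+o(1)\sum\eta^4 .
$$
By Lemma \ref{flip}, the second and third terms add up to at most
$$
\sum\Big(g'\zeta^2+\frac12g''\eta^2\zeta\Big)=-\frac1{16}\sum\frac{(g'')^2}{g'}\eta^4 .
$$
We obtain
$$
Q_x(\eta)\geq\frac1{12}\sum\big(-g'\,Sg+o(1)\big)\eta^4 .
$$
The functions $-g_i'Sg_i$ are bounded below on $I_i$ by a positive constant. So there exist $r,\kappa_0>0$ such that $Q_x(\eta)\geq\kappa_0r^4$ whenever $\|\eta\|_\infty=r$. The lemma follows by homogeneity, with $\kappa=\kappa_0r^2$.
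\qed

\begin{prop}\label{gap}
There exists $\lambda>0$ such that $D-T\geq\lambda$ for each minimizing $x$ which stays in $I$.
\end{prop}

\proof
We use the localization argument familiar for Schr\"odinger operators. Given $N\geq2$, let $\chi(j)=\sqrt{2/N}\sin(\pi j/N)$ for $0\leq j\leq N$, and $\chi(j)=0$ otherwise. Then $\sum\chi(j)^2=1$ and $\sum\chi(j)\chi(j+1)=\cos(\pi/N)$. For finitely supported $\eta$, set $\eta^{(l)}_j=\chi(j-l)\eta_j$. We have
$$
\sum_{l\in\Zm}Q_x(\eta^{(l)})
=Q_x(\eta)+2\Big(1-\cos\frac\pi N\Big)\sum_j\langle B\eta_j,\eta_{j+1}\rangle
\leq Q_x(\eta)+\frac{\pi^2}{N^2}\|\eta\|^2 .
$$
Each $\eta^{(l)}$ has at most $nN$ non-zero coordinates, so $Q_x(\eta^{(l)})\geq\kappa\|\eta^{(l)}\|^2/(nN)$ by Lemma \ref{sup}. Summing over $l$, we get
$$
Q_x(\eta)\geq\Big(\frac{\kappa}{nN}-\frac{\pi^2}{N^2}\Big)\|\eta\|^2 ,
$$
and the constant is positive when $N$ is large.
\qed

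Uniform hyperbolicity follows from this proposition by the theorem of Aubry, MacKay and Baesens, recalled as (H) in the appendix.

\section{Comparison of two configurations}\label{comparison}

We prove the second half of Theorem B and the Addendum. The difference of two stationary configurations solves a linear equation whose coefficients are slopes of chords of the functions $g_i$. We show that this equation inherits the stability of the two configurations.

\subsection{Two inequalities}

The first inequality is a standard consequence of negative Schwarzian derivative, see \cite{MS}.

\begin{lem}\label{chord}
There exists $\epsilon>0$ such that, for $g=g_i$ and $p,q\in I_i$,
$$
\int_0^1g'(p+t(q-p))\,dt\geq\sqrt{g'(p)g'(q)}+\epsilon(q-p)^2 .
$$
\end{lem}

\proof
The function $\psi=(g')^{-1/2}$ satisfies $\psi''=-\frac12\psi\,Sg\geq2\epsilon_0>0$ on $I_i$. With $l(t)=(1-t)\psi(p)+t\psi(q)$, we thus have
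$$
0<\psi(p+t(q-p))\leq l(t)-\epsilon_0t(1-t)(q-p)^2 .
$$
We raise this to the power $-2$ and integrate, using that $l$ is bounded and that $\int_0^1l^{-2}dt=1/(\psi(p)\psi(q))$.
\qed

The second is a case of the classical interpolation inequality for operator norms.

\begin{lem}\label{mean}
Let $T$ be a symmetric matrix, and let $D,D'$ be positive diagonal matrices such that $\pm T\leq\theta D$ and $\pm T\leq\theta D'$. Then $\pm T\leq\theta\sqrt{DD'}$.
\end{lem}

\proof
The matrices $P=D^{-1/2}TD^{-1/2}$ and $P'=D'^{-1/2}TD'^{-1/2}$ have norm at most $\theta$. Setting $E=D^{1/4}D'^{-1/4}$, we have
$$
R:=(DD')^{-1/4}\,T\,(DD')^{-1/4}=EPE=E^{-1}P'E^{-1}.
$$
Hence $R^2=EPP'E^{-1}$ has spectral radius at most $\theta^2$. Since $R$ is symmetric, $\|R\|\leq\theta$.
\qed

\subsection{End of the proof of Theorem B}

Let $K$ be a common upper bound of the functions $g_i'$. We may assume that $\lambda<K$, and we set $\theta=1-\lambda/K$. Let $D$ and $D'$ be the diagonal operators of $x$ and $y$. Proposition \ref{gap} and Lemma \ref{flip} give
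\begin{equation}\label{theta}
\pm T\leq\theta D,\qquad\pm T\leq\theta D' .
\end{equation}
We may assume that $N\geq1$. Let $d=y-x$. For $\alpha=(j,i)$ with $|j|\leq N$, the points $x_\alpha$ and $y_\alpha$ lie in the same translate of $I_i$. So $|d_\alpha|\leq2\pi$, and by Lemma \ref{chord}
\begin{equation}\label{secant}
(Td)_\alpha=M_\alpha d_\alpha,\qquad M_\alpha\geq\sqrt{D_\alpha D'_\alpha}+\epsilon d_\alpha^2 ,
\end{equation}
where $M_\alpha$ is the mean of $g_\alpha'$ between $x_\alpha$ and $y_\alpha$.

We now restrict all vectors and matrices to the indices with $|j|<N$. The inequalities (\ref{theta}) remain true. Equation (\ref{secant}) becomes $(M-T)d=\rho$, where the boundary term $\rho$ is supported on $|j|=N-1$ and is bounded independently of $N$. By Lemma \ref{mean}, the matrix $R=M^{-1/2}TM^{-1/2}$ has norm at most $\theta$. Therefore
$$
d=\sum_{m\geq0}M^{-1/2}R^mM^{-1/2}\rho .
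$$
Since $R$ couples only equal or adjacent values of $j$, the terms with $m<N-1$ vanish at $j=0$. The entries of $M$ are bounded below by a positive constant, so $|d_0|\leq C\theta^N$.
\qed

\subsection{Proof of the Addendum}

In this case (\ref{theta}) holds with $\theta=1$, by Lemma \ref{flip}. The sequence $d$ is bounded, and (\ref{secant}) holds for all $\alpha$. Let $\chi_j=\max(0,1-|j|/N)$. Lemma \ref{mean} gives $T\leq\sqrt{DD'}$ on finitely supported vectors. Using $(M-T)d=0$, we get
$$
\epsilon\sum_{\alpha=(j,i)}\chi_j^2d_\alpha^4\leq\langle(M-T)\chi d,\chi d\rangle
=\sum_j(\chi_{j+1}-\chi_j)^2\langle Bd_j,d_{j+1}\rangle=O(1/N).
$$
Letting $N\to\infty$, we conclude that $d=0$.
\qed

\section{Location of the minimizers}\label{location}

For $g(x)=2x+k\sin x$ and $t=-\cos x$, we have
\begin{equation}\label{Sg}
g'=2-kt,\qquad 2(g')^2Sg=k\big(4t-k(3-t^2)\big).
\end{equation}

\subsection{Proof of Theorem C}

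Let $x$ be stable, let $K=2+\max k_i$, and let $(e_i)$ be the standard basis of $\Rm^n$. We evaluate $Q_x$ on the vector whose only non-zero terms are $\eta_j=e_i$ and $\eta_{j+1}=Be_i/K$. This gives
$$
0\leq Q_x(\eta)\leq g_i'(x_j^i)-|Be_i|^2/K .
$$
Hence $x$ stays in the product of the intervals
$$
I_i=\{p\in[-\pi,\pi]:g_i'(p)\geq|Be_i|^2/K\}.
$$
Since $k_i\geq2$, these intervals do not contain $\pm\pi$. On them we have $t<1$, so
$$
4t-k_i(3-t^2)\leq2(t+3)(t-1)<0 .
$$
By (\ref{Sg}) their product is a Schwarzian box, and Theorem B and the Addendum apply.
\qed

\subsection{The standard map for $4/3\leq k\leq2$}

When $k<2$, the Schwarzian derivative is positive near $\pi$. We have to show that minimizers avoid this region.

\begin{prop}\label{hole}
If $4/3\leq k\leq2$, no minimizing configuration of the standard map satisfies $|x_0-\pi|\leq0.66$.
\end{prop}

We compare a minimizer with its mirror image. We write $\sinc u=(\sin u)/u$, with $\sinc0=1$.

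\begin{lem}\label{mirror}
Let $x$ be minimizing, with $x_0\leq\pi$. Set
$$
u_j=\pi-\frac{x_j+x_{-j}}2,\qquad w_j=\frac{x_j-x_{-j}}2,\qquad\gamma_j=-\cos w_j\,\sinc u_j .
$$
Then $u_j\geq0$ for all $j$,
\begin{align}
u_{j+1}+u_{j-1}&=(2+k\gamma_j)u_j,\label{u}\\
w_{j+1}+w_{j-1}&=2w_j-k\cos u_j\sin w_j,\label{w}
\end{align}
and, for all $\xi\in\ell^2$,
\begin{equation}\label{form}
\sum_j\big((\xi_{j+1}-\xi_j)^2+k\gamma_j\xi_j^2\big)\geq0 .
\end{equation}
\end{lem}

\proof
We have $x_{\pm j}=\pi-u_j\pm w_j$. Equations (\ref{u}) and (\ref{w}) come from the sum and the difference of (\ref{EL}) at $j$ and at $-j$.

The configuration $\tilde x_j=2\pi-x_{-j}$ is minimizing, and $\tilde x_{j+q}-\tilde x_j=x_{-j}-x_{-j-q}$. So it has the same rotation number as $x$ and, if this number is rational, the same type. By (M2), $x$ and $\tilde x$ are comparable. Since $\tilde x-x=2u$ and $u_0\geq0$, the sequence $u$ is either positive or identically zero.

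If $u=0$, then $\gamma_j=\cos x_j$ and (\ref{form}) is the stability of $x$. If $u>0$ and $\xi$ is finitely supported, (\ref{u}) shows that the left side of (\ref{form}) equals
$$
\sum_j u_ju_{j+1}\Big(\frac{\xi_{j+1}}{u_{j+1}}-\frac{\xi_j}{u_j}\Big)^2 .
$$
The inequality extends to $\ell^2$ by density.
\qed

\noindent\textsc{Proof of Proposition \ref{hole}. }
Suppose that such a configuration exists. Replacing it by $\tilde x$ if necessary, we have $x_0=\pi-s$ with $0\leq s\leq0.66$. Thus $u_0=s$, $w_0=0$, and $\gamma_0\leq-0.928$. The sequence $\gamma$ is even and $|\gamma_j|\leq1$. We set $\delta=k-4/3$.

\medskip
\noindent\textbf{Two test vectors.}
We apply (\ref{form}) to an even sequence with $\xi_0=(1-0.464k)^{-1}$ and $\xi_1=1$. After division by $2k$, and since $1/k\leq3/4$, we get
$$
\gamma_1+\frac34\sum_{j\geq1}(\xi_{j+1}-\xi_j)^2+\sum_{j\geq2}\gamma_j\xi_j^2\ \geq\ z(k):=\frac{0.464}{1-0.464k}.
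$$
As $z(4/3)>1.216$ and $z'=z^2$, we have $z(k)\geq1.216+\delta$. A geometric tail $\xi_{i+m}=3^{-m}\xi_i$, $m\geq1$, contributes at most $(\frac38+\frac18)\xi_i^2=\frac12\xi_i^2$ to the left side.

Starting the tail at $i=1$ gives $\gamma_1+\frac12\geq z(k)$. Since $z(3/2)>3/2$, we obtain
\begin{equation}\label{first}
k<3/2,\qquad\gamma_1\geq0.716 .
\end{equation}
Taking $\xi_2=0.6$, $\xi_3=0.4$ and starting the tail at $i=3$ gives
\begin{equation}\label{second}
\Gamma:=\gamma_1+0.36\,\gamma_2+0.16\,\gamma_3\geq z(k)-0.23\geq0.986+\delta .
\end{equation}
We will show that this is incompatible with (\ref{u}) and (\ref{w}).

\medskip
\noindent\textbf{The sequence $u$.}
By (\ref{u}) and (\ref{first}),
$$
u_1\leq0.382s,\qquad u_2\leq3.5u_1-s,\qquad u_3\leq3.5u_2-u_1\leq11.25u_1-3.5s .
$$
So $u_1,u_2\in[0,0.253]$ and $u_3\in[0,0.53]$. It follows that
\begin{equation}\label{small}
k\cos u_j\geq1.29\ \text{ and }\ \sinc u_j\geq0.98\quad(j=1,2),\qquad\sinc u_3\geq0.95 .
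\end{equation}

\noindent\textbf{The sequence $w$.}
Neither (\ref{w}) nor $\gamma$ changes if we replace $w$ by $-w$. We may therefore assume that $w_1\equiv\pi+e$ modulo $2\pi$, with $e\in[0,\pi]$. By (\ref{first}) we have $\cos e\geq\gamma_1\geq0.716$, hence $e\leq0.773$. Equation (\ref{w}) gives $w_2\equiv A$ and $w_3\equiv Y-\pi$, where
$$
A=2e+k\cos u_1\sin e,\qquad Y=2A-e-k\cos u_2\sin A .
$$
Thus $\gamma_2=-\cos A\,\sinc u_2$ and $\gamma_3=\cos Y\,\sinc u_3$. From $0.9e\leq\sin e\leq\min(e,0.7)$ and (\ref{small}), we get
$$
0\leq A\leq2.6,\qquad\frac A{2+k}\leq e\leq0.32A .
$$
If $A\leq1$, then $\gamma_2\leq-0.98\cos1$, so $\Gamma\leq1-0.19+0.16=0.97$. This contradicts (\ref{second}).

Assume now that $1\leq A\leq2.6$. We have $e\geq0.3A-0.24\delta$, so
$$
\gamma_1\leq\cos(0.3A)+0.24\delta .
$$
Set $Y_0(A)=1.68\min(A,2.2)-4/3$, which belongs to $[0.34,2.37]$. We have
$$
Y_0-\delta\leq1.68A-k\leq Y\leq\tfrac{12}7A-1.29\sin A\leq3.8\leq2\pi-Y_0 ,
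$$
where we used that $\frac{12}7A-1.29\sin A$ is increasing. Hence $\cos Y\leq\cos Y_0+\delta$. By (\ref{small}), omitting the factors $\sinc u_2$ and $\sinc u_3$ changes $\Gamma$ by less than $0.016$. We obtain
$$
\Gamma\leq G(A)+0.016+0.4\delta,
$$
where
$$
G(A)=\cos(0.3A)-0.36\cos A+0.16\cos Y_0(A).
$$
We evaluate $G$ at five points:
$$
\begin{array}{c|ccccc}
A&1&1.4&1.8&2.2&2.6\\ \hline
G(A)\leq&0.912&0.936&0.921&0.889&0.906
\end{array}
$$
Between consecutive points, $G$ is smooth and
$$
|G''|\leq0.09+0.36+0.16\cdot1.68^2<1 .
$$
So $G\leq0.936+0.4^2/8=0.956$ on $[1,2.6]$. This gives $\Gamma\leq0.972+0.4\delta$, which contradicts (\ref{second}).
\qed

\section{Description of the Mather measures}\label{description}

We prove Theorem A.

\subsection{Hyperbolicity and coding}

If $4/3\leq k<2$, Proposition \ref{hole} shows that all minimizers stay in $I=[-\pi+0.66,\pi-0.66]$. On this interval $g'>0$ and $t\leq\cos0.66<0.79$, so
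$$
4t-k(3-t^2)\leq\tfrac43(t^2+3t-3)<0 .
$$
By (\ref{Sg}), $I$ is a Schwarzian box. If $k\geq2$, we use the box $I\subset\,]-\pi,\pi[$ of Theorem C. In both cases Theorem B applies to all minimizers, and $\Lambda$ is uniformly hyperbolic.

The code is continuous on $\Lambda$, because the translates of $I$ are at a positive distance from each other. By Theorem B, two points of $\Lambda$ whose codes agree for $|j|\leq N$ are at distance $O(\theta^N)$. Since $\Lambda$ is closed, the code is a homeomorphism onto a closed shift-invariant subset of $\Zm^\Zm$.

Let $x$ be minimizing and let $q\geq1$. By (M1), there is an integer $p$ such that $2\pi p\leq x_{j+q}-x_j<2\pi(p+1)$ for all $j$. As $a_j=\lfloor(x_j+\pi)/2\pi\rfloor$, we get $a_{j+q}-a_j\in\{p,p+1\}$. So the code is balanced, and its slope is the rotation number of $x$.

Conversely, let $\omega$ be irrational. The set of codes meets the minimal set $\mB_\omega$ by (M1), hence contains it. These sets have a dense union in $\mB$ by (S3), so the set of codes is $\mB$.

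Finally, (S3) shows that each bounded part of $\Lambda$ is covered by $O(N^3)$ sets of diameter $O(\theta^N)$. Hence $\Lambda$ has dimension zero, as was known for hyperbolic cantori \cite{Mk}.

\subsection{Uniqueness}

The code conjugates $\Lambda_\omega$ to $\mB_\omega$. By (S2), $\Lambda_\omega$ carries only one invariant probability measure, which is periodic if $\omega$ is rational. With (M3), this proves the uniqueness of the Mather measures and of the periodic minimizing orbits.

Let $\omega$ be irrational. Then $\Lambda_\omega$ is a minimal Cantor set by (S1). The minimizers of rotation number $\omega$ are totally ordered by (M2), and a gap is a pair of neighbours for this order. To each of these minimizers we associate the number $t=\sup_j(a_j-j\omega)$, which is the parameter of its itinerary in (S1). This map is non-decreasing and onto $\Rm$, so two neighbours have the same image.

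A minimizer is determined by its itinerary. The fibre above $t$ therefore has two points if $t\in\Zm+\omega\Zm$, and one point otherwise. The gaps are thus the fibres above $\Zm+\omega\Zm$. Shifts of the index and translations by $2\pi$ permute these fibres transitively.

\subsection{The staircase}

There is no invariant circle in $\Lambda$, so each rational step is non-trivial by (M4). Completeness could now be deduced from \cite{SX}. We give a direct proof based on the coding, in the spirit of Aubry's work for large $k$ \cite{Au92}.

We treat $\omega\in[0,1]$, the other unit intervals being similar. Let us see $F=h(x_{-1},x_0)$ as a function of the code $b\in\mB\cap\{0,1\}^\Zm$. By Theorem B, we can write $F=\sum_{N\geq1}F_N$, where $F_N$ depends only on $b_{-N},\dots,b_N$ and $|F_N|=O(\theta^N)$. By (M3) and (S2),
\begin{equation}\label{beta}
\beta(\omega)=\int_0^1F(b(\omega,t))\,dt=\sum_N\beta_N(\omega),
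\end{equation}
where $\beta_N(\omega)=\int_0^1F_N(b(\omega,t))\,dt$.

The function $\beta_N$ is continuous by dominated convergence. Its integrand is constant on the arcs cut in $\Rm/\Zm$ by the points $-j\omega$, $-N-1\leq j\leq N$. Two of these points meet only when $\omega$ is a fraction of denominator at most $2N+1$. Between two consecutive such fractions, each arc keeps its value of $F_N$, and its length is affine in $\omega$ with slope $O(N)$. So $\beta_N$ is affine there, with slope $O(N^2\theta^N)$.

For a given $N$, these fractions cut $[0,1]$ into $O(N^2)$ open intervals. On each of them, $\beta$ is the sum of an affine function and of a function with Lipschitz constant $O(N^2\theta^N)$. Recall that $2\pi c\in\partial\beta(\omega(c))$. The classes $c$ such that $\omega(c)$ is an irrational number of $[0,1]$ are therefore covered by $O(N^2)$ intervals of length $O(N^2\theta^N)$. They form a set of dimension zero.

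\subsection{Dependence on $k$}

Fix $k_0>4/3$ and a minimizer $x$ for this parameter. The constants below do not depend on $x$. By (\ref{theta}), the operator $P=D^{-1/2}TD^{-1/2}$ has norm at most $\theta$ on $\ell^2$. Since it is tridiagonal, $P^m$ has norm at most $(2m+1)\theta^m$ on $\ell^\infty$. So $D-T$ has a uniformly bounded inverse on $\ell^\infty$.

We apply the holomorphic implicit function theorem in $\ell^\infty$ to the equation
$$
2d-Td+k\sin(x+d)-k_0\sin x=0 .
$$
It provides a holomorphic solution $d(k)$ on a fixed complex disc around $k_0$, with $\|d(k)\|_\infty=O(|k-k_0|)$.

For real $k$ close to $k_0$, the configuration $x+d(k)$ is real and stationary. It is stable by Proposition \ref{gap}, and it has the same itinerary as $x$. By (\ref{Sg}), the points of $]-\pi,\pi[$ where $g'>0$ and $Sg<0$ form an open interval. Both $x+d(k)$ and the minimizer of parameter $k$ with this itinerary stay in a compact subinterval of it. By the Addendum, they are equal.

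The minimizer is thus analytic in $k$. So is $\beta(\omega)$, since (\ref{beta}) expresses it as the integral of a uniformly bounded family of holomorphic functions. This completes the proof of Theorem A.
\qed

\appendix

\section{Notations and classical results}

\begin{itemize}
\item
We denote by $\|\cdot\|$ the $\ell^2$ norm and the associated operator norm, and by $\|\cdot\|_\infty$ the supremum of the absolute values of the coordinates. Inequalities between symmetric operators are inequalities of quadratic forms.

\item[(H)]
If the operators $D-T$ along the orbits of an invariant set of $f$ are invertible on $\ell^2$, with uniformly bounded inverses, then this set is uniformly hyperbolic \cite{AMB}.
\end{itemize}

The next four facts concern the case $n=1$. See \cite{Ba} for (M1) and (M2), and \cite{Ma90,Ma91} for (M3) and (M4). Two configurations are \emph{comparable} if their difference is everywhere positive, everywhere negative, or identically zero.

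\begin{itemize}
\item[(M1)]
A minimizing configuration $x$ is comparable with each of its translates $(x_{j+q}-2\pi p)_j$, $p,q\in\Zm$. It has a rotation number $\lim x_j/(2\pi j)$, and every real number occurs.

\item[(M2)]
Two minimizers with the same irrational rotation number are comparable. If the rotation number is $p/q$ in lowest terms, call \emph{type} the sign ($+$, $-$ or $0$) of $x_{j+q}-x_j-2\pi p$. Two minimizers with the same rational rotation number and the same type are comparable.

\item[(M3)]
The function $\beta$ is strictly convex and superlinear. The value $\beta(\omega)$ is attained, and the measures which attain it are carried by $\Lambda_\omega$.

\item[(M4)]
If $\beta$ is differentiable at a rational $\omega$, then $\Lambda_\omega$ is an invariant circle.
\end{itemize}

The last three facts concern balanced sequences, see \cite{MH} and \cite[Chapter 2]{Lo}. Each balanced sequence has a mean value, called its slope. We denote by $\mB_\omega$ the set of those of slope $\omega$, and we set
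$$
b(\omega,t)_j=\lfloor j\omega+t\rfloor-\lfloor(j-1)\omega+t\rfloor .
$$

\begin{itemize}
\item[(S1)]
For irrational $\omega$, the set $\mB_\omega$ is a Cantor set on which the shift is minimal. It consists of the difference sequences of $a_j=\lfloor j\omega+t\rfloor$ and of $a_j=\lceil j\omega+t\rceil-1$, $t\in\Rm$.

\item[(S2)]
For every $\omega$, the only shift-invariant probability measure on $\mB_\omega$ is the image of the Lebesgue measure of $[0,1]$ by $t\mapsto b(\omega,t)$.

\item[(S3)]
The sequences of irrational slope are dense in $\mB$. The number of balanced words of length $N$ on two letters is $O(N^3)$.
\end{itemize}

\end{document}
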